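# The fixed point property for posets is not preserved by products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC two chain-complete posets of cardinality continuum that have the fixed point property and whose product does not. This answers the product problem for ordered sets. More generally, among the subproducts of finitely many posets, any pattern of fixed point properties that is closed under omitting factors can occur.

## 1. Introduction

A poset has the *fixed point property* (FPP) if every monotone self-map has a fixed point. It is *chain-complete* if every nonempty chain has a supremum and an infimum. The following problem has been studied since the 1980s [12, 19, 20].

> **Product problem.** If $P$ and $Q$ have the FPP, must $P\times Q$ have the FPP?

**Previous results.** The answer is known to be yes in these cases:

- one factor has the strong fixed point property (Duffus and Sauer [12]);
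- the factors are finite (Roddy [17]);
- one factor is chain-complete and has no infinite antichain (Roddy, Rutkowski and Schröder; see Niederle [15]);
- one factor has width at most three (Roddy [18]).

Niederle [15, 16] gave further sufficient conditions. The topological analogue is false even for polyhedra [8]. For posets, I know of no earlier counterexample, even under additional set-theoretic axioms.

**New results.** Let $\mathbb N=\{0,1,\dots\}$. A subset of $\mathbb N$ is *syndetic* if it is infinite and has bounded gaps.

**Theorem 1.** There are chain-complete posets $P_A$ $(A\subseteq\mathbb N)$, of cardinality $2^{\aleph_0}$ when $A\neq\emptyset$, such that:

1. $P_{A\cup B}\cong P_A\times P_B$ whenever $A\cap B=\emptyset$;
2. $P_A$ has the FPP if and only if $A$ is not syndetic.

Splitting $\mathbb N$ into two sets that both contain arbitrarily long intervals gives a negative answer to the product problem. It also shows that the antichain hypothesis in the third result above cannot be dropped.

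**Corollary 2.**

1. There is a chain-complete poset $R$ with the FPP such that $R\times R$ lacks the FPP.
2. Let $\mathcal F$ be a nonempty family of subsets of $\{1,\dots,k\}$ that is closed under subsets. There are chain-complete posets $Q_1,\dots,Q_k$ such that $\prod_{i\in F}Q_i$ has the FPP if and only if $F\in\mathcal F$.

**Method.** The strategy comes from Goldstern and Shelah [14]. They code relations into an order by attaching finite configurations. They then use a construction of length continuum to defeat every large family of unwanted behaviour, so that each monotone map is trivial apart from a small set.

Here we code the arcs of a digraph by attaching squares. The poset $P_A$ is a covering of a product of the resulting posets, with coordinates indexed by $A\times\mathbb N$. The coding forces each output coordinate of a monotone map to depend essentially on at most one input coordinate. A transfinite recursion defeats every large family of dependencies that jump across long gaps of $A$. If $A$ is not syndetic, the dependencies are then well-founded off a small set, and this yields a fixed point. If $A$ is syndetic, a shift survives and has no fixed point. A base tree replaces the forcing of [14], so no extra axiom is needed.

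We use the Abian–Brown theorem [1]: a monotone self-map $f$ of a chain-complete poset has a fixed point if some $x$ is comparable with $f(x)$. It has the following consequence.

> **(AB)** If two monotone self-maps of a chain-complete poset satisfy $f\le g$, then $f$ has a fixed point if and only if $g$ does.

## 2. A poset attached to a digraph

Let $D$ be an orientation of a triangle-free simple graph. We call its vertices *letters*. A *clique* is the empty set, a single letter, or a pair of adjacent letters. Define
$$G(D)=\langle\, x\in D\mid xyx^{-1}=y^{-1}\text{ whenever }x\to y\,\rangle .$$
This is a twisted right-angled Artin group [13]. Directed cycles are known to obstruct orderability of such groups [2], and we use them in a similar spirit.

We say that $g$ *inverts* $h$ if $ghg^{-1}=h^{-1}$. We repeatedly use the following observation.

> **(K)** If a homomorphism into a torsion-free group kills $g$, it kills every element that $g$ inverts.

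Write $|g|$ for word length. Let $\operatorname{odd}(g)$ be the set of letters with odd exponent sum in $g$. This is a homomorphism to the group of finite sets of letters under symmetric difference.

The presentation complex of $G(D)$ is a square complex. Its vertex link has vertices $x^{\pm1}$, and each arc $x\to y$ contributes the four edges between $x^{\pm1}$ and $y^{\pm1}$, once each. So the link is simple and triangle-free. By Gromov's link condition [9, Ch. II.5], the universal cover $Y$ is a CAT(0) square complex. In particular $G(D)$ has a two-dimensional classifying space and is torsion-free.

The cells of $Y$ are indexed by pairs $(g,C)$, where $g\in G(D)$ is the *origin* and the clique $C$ is the *label*. The vertices of this cell lie in $g\langle C\rangle$. The group acts freely by $h(g,C)=(hg,C)$. We order the cells by the face relation.

Let $K(D)$ be the set of intervals $[\alpha,\beta]$, $\alpha\le\beta$, of the poset of cells, ordered by inclusion. Its chains have at most three elements. We identify $g\in G(D)$ with the minimal element $[g,g]$, and call such elements *vertices*.

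Let $\|[\alpha,\beta]\|$ be the largest word length of a vertex of $\beta$. The norms of comparable elements differ by at most $2$.

**Lemma 3.** If $x\in K(D)$ and $gx$ have a common upper bound or a common lower bound, then $g=1$.

*Proof.* Distinct cells in one interval have distinct labels. If $x,gx\le z$ and $\beta$ is a cell in $x$, then $\beta$ and $g\beta$ lie in $z$ and have the same label. Hence $g=1$. If $z\le x,gx$, then $z,g^{-1}z\le x$, and the first case applies. ∎

**Lemma 4.** There are monotone maps $\lambda_t:K(D)\to K(D)$ $(t\in\mathbb N)$ with
$$\lambda_0\le\lambda_1\ge\lambda_2\le\lambda_3\ge\cdots,$$
such that $\lambda_0$ is constantly $1$, $\|\lambda_t(x)\|\le\|x\|$, and $\lambda_t(x)=x$ for $t\ge4\|x\|$.

*Proof.* We use the standard description of a pointed CAT(0) cube complex [3, 5; see also 10, §3]. Order the hyperplanes by $H<H'$ if $H$ separates $H'$ from $1$. Identify a vertex $g$ with the set of hyperplanes separating it from $1$. This is a down-set of size $|g|$, and every down-set contained in it is again a vertex. The cells correspond to pairs $(a,b)$ of vertices with $a\subseteq b$ and with $b\setminus a$ consisting of maximal elements of $b$. The vertices of that cell are the sets between $a$ and $b$.

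Let $b_{\le k}$ be the set of $H\in b$ such that every chain with top $H$ has at most $k$ elements. The formulas
$$f_{2k}(a,b)=(a_{\le k},b_{\le k}),\qquad f_{2k+1}(a,b)=(a_{\le k},b_{\le k+1})$$
define monotone maps from cells to cells, with $f_{2k}\le f_{2k+1}\ge f_{2k+2}$. The map $f_0$ is constant, and $f_s$ fixes $(a,b)$ when $s\ge2|b|$.

Let $f_s^-\le f_s^+$ be the maps $f_s,f_{s+1}$ in increasing order. Put
$$\lambda_{2s}[\alpha,\beta]=[f_s\alpha,f_s\beta],\qquad \lambda_{2s+1}[\alpha,\beta]=[f_s^-\alpha,f_s^+\beta].$$
These maps have the stated properties. ∎

Call two elements $w,w'$ of a poset *close* if $w\le u_1\ge u_2\le u_3\ge w'$ for some $u_1,u_2,u_3$. Monotone maps preserve closeness. For a letter $x$, let $e$ be the edge from $1$ to $x$. Then
$$1\le[1,e]\ge[e,e]\le[x,e]\ge x,$$
so $1$ and $x$ are close.

**Lemma 5 (decoding).** Let $E$ be a strongly connected digraph with at least one arc. Let $g_x\in G(D)$ $(x\in E)$ be elements, not all trivial, such that $g_x$ inverts $g_y$ whenever $x\to y$. Suppose that $w\in K(D)$ is close to $g_xw$ for every $x$. Then:

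1. there is a digraph homomorphism $\varphi:E\to D$ with $\operatorname{odd}(g_x)=\{\varphi(x)\}$;
2. $w$ is a vertex, and each $w^{-1}g_xw$ lies in a subgroup generated by a clique.

*Proof.* By (K) and strong connectivity, every $g_x$ is nontrivial. After translating $w$ and conjugating the $g_x$, we may assume that the top cell $\beta$ of $w$ is $(1,C)$.

Fix $x$ and take $w\le u_1\ge u_2\le u_3\ge g_xw$. Let $\delta$ be a cell in $u_2$, with label $C'$. Two cells in a common interval share a vertex, so $\delta$ meets both $\beta$ and $g_x\beta$. Therefore $g_x\in\langle C\cup C'\rangle$. The set $C_x=C\cup C'$ is a clique, since $\beta$ and $\delta$ are faces of the top cell of $u_1$.

It follows that $g_x$ can be written as $a^p$, or as $a^pb^q$ with $a\to b$, where the letters belong to $C_x$ and $p\ne0$. Choose such an expression and put $\varphi(x)=a$.

For a letter $a$, define a homomorphism $\rho_a:G(D)\to\operatorname{Isom}(\mathbb Z)$ as follows. Send $a$ to translation by $1$, every $z$ with $z\to a$ to the reflection $n\mapsto-n$, and all other letters to the identity. These assignments satisfy the defining relations.

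Let $x\to y$ and $a=\varphi(y)$. Then $\rho_a(g_y)$ is a nonzero translation, so $\rho_a(g_x)$ is a reflection. Hence
$$\text{some } z\in\operatorname{odd}(g_x)\text{ satisfies } z\to\varphi(y).\tag{1}$$

Suppose $g_y=a^pb^q$ with $a\to b$. Then $z$ and $b$ are distinct and nonadjacent. Since $z\in C_x$, we get $b\notin C_x$. Killing all other letters gives a homomorphism onto $\langle z,b\mid z^2,b^2\rangle$. It sends $g_x$ to $z$ and $g_y$ to $b^q$. Since $zbz\neq b$ in that group, $q$ is even.

Every $y$ has an in-neighbour, so $\operatorname{odd}(g_y)\subseteq\{\varphi(y)\}$ for all $y$. Every $x$ has an out-neighbour, so (1) now gives assertion 1.

If $C$ contained a letter $e$, every $\varphi(x)\in C_x$ would be equal or adjacent to $e$. These letters span an oriented star, which has no directed closed walk. But $E$ has one. So $C=\emptyset$, which gives assertion 2. ∎

## 3. The digraphs

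Let $I=\mathbb N\times\mathbb N$. An index $i=(n,j)$ has *level* $o_i=n$ and lies in *row* $j$. Fix pairwise disjoint infinite sets $M_j$ $(j\in\mathbb N)$ of perfect squares.

For $i=(n,j)$, let $R_i$ be the digraph with the following vertices and arcs, where $k$ ranges over the integers $k\ge n$:
$$
\begin{gathered}
r\to p_1\to p_2\to p_3\to r,\qquad r\to q_1\to q_2\to q_3\to q_4\to r,\\
r\to a_k\to b_1\to b_2\to b_3\to b_4\to r,\\
a_k\to c_k\to a_{k+1},\qquad p_2\to a_k\ \text{ if }k\in M_j .
\end{gathered}
$$
Every vertex is reached from $r$ in at most $5$ steps and reaches $r$ in at most $6$. There are closed walks at $r$ of every length at least $12$. Thus
$$\text{from any vertex of }R_i\text{ to any vertex there is a directed walk of length exactly }23.\tag{2}$$

Extend $R_i$ to $D_i$ by adding two letters $s^\flat,s^\sharp$ for every nonidentity involution $s$ of $\mathbb N$ with finite support contained in $[n,\infty)$. Add the arcs
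$$r\to s^\flat,\qquad p_1\to s^\sharp,\qquad s^\flat\to t^\sharp\ \text{ if }st=ts,\qquad c_k\to(k{+}1\;\,k{+}2)^\flat .$$
Apart from the $5$-cycle attached at $r$, the graph is bipartite, with sides
$$\{r,p_2,b_1,b_3,c_k,s^\sharp\}\quad\text{and}\quad\{p_1,p_3,b_2,b_4,a_k,s^\flat\}.$$
So $D_i$ is an oriented triangle-free graph. Put $G_i=G(D_i)$ and $K_i=K(D_i)$. Both are countable.

Let $s^\flat$ and $s^\sharp$ act on $\mathbb N$ as $s$. Let $c_k$ act as the transposition $(k{+}1\;\,k{+}2)$, and let all other letters act trivially. Adjacent letters act as commuting permutations of order at most $2$, so this defines a right action of $G_i$. Note three properties:

- the action preserves $[o_i,\infty)$;
- an element of length at most $1$ carries $o_i$ to any given point of $[o_i,\infty)$;
- every letter of $R_i$ fixes $o_i$.

**Lemma 6.** Let $i,m\in I$. All walks here are directed.

1. The only vertex of $D_m$ lying on closed walks of both lengths $4$ and $5$ is $r$. A closed walk of length $6$ from $r$ begins $r\to a_k$. A walk of length $2$ from $a_k$ to $a_l$ has $l=k+1$ and passes through $c_k$.
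2. If $\varphi:R_i\to D_m$ is a homomorphism, then $i$ and $m$ lie in the same row, $o_i\ge o_m$, and $\varphi(c_k)=c_k$ for all $k\geq o_i$.

*Proof.* Every directed cycle passes through $r$. Those of length less than $8$ are the displayed cycles of lengths $4$, $5$ and $6$. A closed walk of length less than $8$ is therefore one of these cycles. This and the list of arcs give part 1.

For part 2, let $i=(n,j)$ and $m=(n',j')$. By the above, $\varphi$ fixes $r$ and $p_2$, and there is an integer $d$ with $\varphi(a_k)=a_{k+d}$ and $\varphi(c_k)=c_{k+d}$ for all $k\ge n$. The arcs from $p_2$ give $k+d\in M_{j'}$ for all $k\in M_j$ with $k\ge n$. Only finitely many pairs of squares have a given nonzero difference, so $d=0$. Hence $j=j'$ and $n\ge n'$. ∎

## 4. The small sets

For $N\subseteq I$ and $d\in\mathbb N$, let
$$N^{[d]}=\{(n,j):|n-n'|\le d\text{ for some }(n',j)\in N\}.$$

**Lemma 7.** There is an ideal of subsets of $I$, whose members we call *null*, with these properties.

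1. Every row is null.
2. Every null set has finite intersection with all but finitely many rows.
3. If $N$ is null, so is $N^{[d]}$.
4. Let $Z\subseteq\mathbb N$ be infinite. For $j\in Z$, let $O_j\subseteq\mathbb N$ be infinite with unbounded gaps. Then there are an infinite $T\subseteq Z$ and consecutive elements $g(j)<g'(j)$ of $O_j$ $(j\in T)$ such that $\{(g'(j),j):j\in T\}$ is null and $\{(g(j),j):j\in T\}$ is not.

*Proof.* We use the base tree theorem of Balcar, Pelant and Simon [4; see also 7, §6]. It gives a family $\mathcal T$ of infinite subsets of $\mathbb N$ such that:

- under reverse almost inclusion, $\mathcal T$ is a tree of height $\mathfrak h$;
- incomparable members have finite intersection;
- every infinite set contains a member of $\mathcal T$.

Here $\mathfrak h$ is a cardinal with $\mathfrak h\le\mathfrak b$ [7, §6]. That is, any family of fewer than $\mathfrak h$ functions $\mathbb N\to\mathbb N$ is eventually dominated by a single function.

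List all data as in part 4 as $(Z_\xi,(O^\xi_j)_{j\in Z_\xi})$ for $\xi<2^{\aleph_0}$. Every infinite set has $2^{\aleph_0}$ almost disjoint infinite subsets, and hence contains $2^{\aleph_0}$ members of $\mathcal T$. So we can choose distinct $T_\xi\in\mathcal T$ with $T_\xi\subseteq Z_\xi$.

By recursion on the height of $T_\xi$, choose consecutive elements $g_\xi(j)<g'_\xi(j)$ of $O_j^\xi$ for $j\in T_\xi$, so that:

- $g'_\xi(j)\ge g_\xi(j)+j$;
- if $T_\eta$ is a strict predecessor of $T_\xi$, then $g_\xi(j)\ge g'_\eta(j)+j$ for all but finitely many $j\in T_\xi$.

This is possible because there are fewer than $\mathfrak h$ predecessors, and $O^\xi_j$ has arbitrarily long gaps arbitrarily far out. For all $\xi,\eta$ it follows that
$$|g_\xi(j)-g'_\eta(j)|\ge j\quad\text{for all but finitely many }j\in T_\xi\cap T_\eta .\tag{3}$$

Take the ideal generated by the rows and the sets $\{(g'_\eta(j),j):j\in T_\eta\}^{[d]}$. Parts 1–3 are immediate. By (3), the infinite set $\{(g_\xi(j),j):j\in T_\xi\}$ meets every generator in a finite set, so it is not null. This gives part 4. ∎

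## 5. The posets

For $J\subseteq I$ define
$$
\begin{aligned}
X_J&=\Big\{x\in\prod_{i\in J}K_i:\ \|x\|:=\sup_i\|x_i\|<\infty\Big\},\\
\Pi_J&=\Big\{\gamma\in\prod_{i\in J}G_i:\ \sup_i|\gamma_i|<\infty\Big\},\\
\Gamma_J&=\big\{\gamma\in\Pi_J:\ \{i:o_i\cdot\gamma_i\ne o_i\}\text{ is null}\big\}.
\end{aligned}
$$
The poset $X_J$ is ordered coordinatewise and contains $\Pi_J$. The group $\Pi_J$ acts on it from the left, and $\Gamma_J$ is a subgroup. For $S\subseteq J$ we regard $\Gamma_S$ as a subgroup of $\Gamma_J$, extending sequences by $1$. Then $\Gamma_J=\Gamma_S\times\Gamma_{J\setminus S}$.

**Definition.** For $A\subseteq\mathbb N$ and $J=A\times\mathbb N$, let $P_A$ be the set of $\Gamma_J$-orbits on $X_J$. Put $\Gamma_Jx\le\Gamma_Jy$ if $x\le\gamma y$ for some $\gamma\in\Gamma_J$.

We drop the subscript $J$ when it is fixed. The relation is reflexive and transitive. If $x\le\gamma y\le\gamma\delta x$, then $\gamma\delta=1$ by Lemma 3, so $x=\gamma y$. Thus $P_A$ is a poset.

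Theorem 1(1) holds because $X$ and $\Gamma$ both split as products. Clearly $|P_A|\le2^{\aleph_0}$. Equality holds for $A\ne\emptyset$, since the sequence of labels of the top cells of the $x_i$ is an invariant of the orbit.

Let $q:X\to P_A$ be the quotient map, and let $X^k=\{x:\|x\|\le k\}$. We apply the maps $\lambda_t$ coordinatewise. They preserve $X^k$, and they join each of its points to $1$ by $4k$ comparabilities. In particular $X^k$ and $X$ are connected.

**Lemma 8.**

1. The map $q$ restricts to isomorphisms ${\uparrow}x\to{\uparrow}q(x)$ and ${\downarrow}x\to{\downarrow}q(x)$.
2. $P_A$ is chain-complete.
3. $X=\Gamma X^3$.
4. For every monotone $h:P_A\to P_A$ there are a monotone $H:X\to X$ and a homomorphism $\Theta:\Gamma\to\Gamma$ with $qH=hq$ and $H(\gamma x)=\Theta(\gamma)H(x)$.

*Proof.* (1) Surjectivity follows from the definition of the order. Suppose $y,z\ge x$ and $y\le\gamma z$. Then $x$ lies below both $z$ and $\gamma z$, so $\gamma=1$ by Lemma 3, and $y\le z$. The other case is dual.

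(2) Take a chain containing $q(x)$. Its part above $q(x)$ lifts to a chain in ${\uparrow}x$. That chain has a coordinatewise supremum, of norm at most $\|x\|+2$. By (1), its image is the supremum of the original chain. Infima are dual.

(3) Let $v_i$ be the origin of the top cell of $x_i$. Choose $t_i$ with $|t_i|\le1$ and $o_i\cdot t_i=o_i\cdot v_i$. Then $\gamma=vt^{-1}\in\Gamma$ and $\|\gamma^{-1}x\|\le3$.

(4) By (1), two monotone lifts through $q$ of a map on a connected poset are equal if they agree at one point.

Next, let $f\le f'$ be monotone maps into $P_A$, and suppose $f$ has a monotone lift $\tilde f$. Let $\tilde f'(x)$ be the unique lift of $f'(x)$ above $\tilde f(x)$. If $x\le y$, then $\tilde f'(x)$ and $\tilde f'(y)$ both lie above $\tilde f(x)$, so $\tilde f'(x)\le\tilde f'(y)$ by (1). Thus $f'$ has a monotone lift. The same holds if $f\ge f'$.

Fix $x_0$ with $q(x_0)=hq(1)$. Starting from the constant lift $x_0$, lift the maps $hq\lambda_t$ in turn. At $t=4k$ this gives a lift of $hq$ on $X^k$ that sends $1$ to $x_0$. By uniqueness these lifts are compatible. Let $H$ be their union.

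Define $\Theta(\gamma)\in\Gamma$ by $H(\gamma1)=\Theta(\gamma)x_0$. The maps $x\mapsto H(\gamma x)$ and $x\mapsto\Theta(\gamma)H(x)$ lift $hq$ and agree at $1$, so they are equal. Since the action is free, $\Theta$ is a homomorphism. ∎

## 6. If $A$ is syndetic, $P_A$ lacks the FPP

For $n\in A$, let $n^+$ be the next element of $A$. The inclusion $D_{(n^+,j)}\subseteq D_{(n,j)}$ induces a homomorphism $\iota:G_{(n^+,j)}\to G_{(n,j)}$ that respects the actions on $\mathbb N$. Through $(g,C)\mapsto(\iota g,C)$ it also induces an equivariant monotone map $\iota:K_{(n^+,j)}\to K_{(n,j)}$, which does not increase norms.

Put $t_n=(n\;\,n^+)^\flat$ and define a monotone map $F:X\to X$ by
$$F(x)_{(n,j)}=t_n\,\iota(x_{(n^+,j)}).$$
For $\gamma\in\Gamma$ we have $F(\gamma x)=\gamma'F(x)$, where
$$\gamma'_{(n,j)}=t_n\,\iota(\gamma_{(n^+,j)})\,t_n^{-1}.$$
This element fixes $n$ whenever $\gamma_{(n^+,j)}$ fixes $n^+$. Since $n^+-n$ is bounded, Lemma 7(3) gives $\gamma'\in\Gamma$. So $F$ induces a monotone self-map of $P_A$.

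Suppose this map has a fixed point, so that $F(x)=\gamma x$ for some $x\in X$ and $\gamma\in\Gamma$. By Lemma 7(2), there is a row $j$ such that $\gamma_{(n,j)}$ fixes $n$ for all large $n\in A$. Let $v_n$ be the origin of the top cell of $x_{(n,j)}$. Then $\gamma_{(n,j)}v_n=t_n\,\iota(v_{n^+})$. Applying both sides to $n$ gives
$$n\cdot v_n=n^+\cdot v_{n^+}\qquad\text{for all large }n\in A.$$
Thus $n\cdot v_n$ is eventually constant. But $n\cdot v_n\ge n$ for all $n\in A$, a contradiction. ∎

## 7. Homomorphisms out of $\Gamma$

Write $r_S$ for the sequence that equals $r$ on $S$ and $1$ elsewhere.

**Lemma 9.** Let $J\subseteq I$, and let $\theta$ be a homomorphism from $\Gamma_J$ to a torsion-free group. If $\theta(r_J)=1$, then $\theta$ is trivial.

*Proof.* Let $S\subseteq J$. In the list $r_J,(p_1)_S,(p_2)_S,(p_3)_S,r_S$, each term inverts the next. So $\theta(r_S)=1$ by (K). The hypothesis therefore passes to subsets, and we may split $J$ into finitely many pieces and treat each separately.

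Sort the letters into finitely many *kinds*: the $a_k$, the $c_k$, the $s^\flat$, the $s^\sharp$, and one kind for each remaining letter. Call $(x_i)_{i\in J}$ *pure* if all $x_i$ are letters of one kind. Write $x\to y$ if $x_i\to y_i$ for all $i$. Every pure $x$ is the last term of a chain
$$r_J=x^0\to x^1\to\dots\to x^l=x\tag{4}$$
of pure sequences in which all terms before the last act trivially on $\mathbb N$.

Each $\gamma\in\Gamma_J$ is the product of an element with null support and an element fixing $o=(o_i)_i$ in every coordinate.

If $S$ is null, then $\Gamma_S=\Pi_S$. This group is generated by the pure sequences on subsets of $S$, and $\theta$ kills those by (4) and (K). It remains to treat the stabilizer of $o$.

The group $\Pi_J$ acts on $\Omega=\prod_{i\in J}[o_i,\infty)$. For $u\in\Omega$, let $t_u$ have $i$-th coordinate $(o_i\;u_i)^\flat$, or $1$ if $u_i=o_i$. Define
$$\kappa(u,\gamma)=\theta\big(t_u\,\gamma\,t_{u\gamma}^{-1}\big).$$
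Then $\kappa(u,\gamma\delta)=\kappa(u,\gamma)\kappa(u\gamma,\delta)$. In particular $\kappa(u,\cdot)$ is a homomorphism on the stabilizer of $u$, and for $u=o$ that homomorphism is $\theta$.

It suffices to prove $\kappa(u,x)=1$ whenever each $x_i$ is a letter or $1$. The element $t_uxt_{ux}^{-1}$ is computed coordinatewise. So, by splitting $J$, we may assume that $x$ is pure and that any two of $o,u,ux$ agree everywhere or differ everywhere.

We first establish four rules, valid for all $u\in\Omega$ and all pure $x,y$.

- **(a)** If $ux=u$, then $\kappa(u,x)=1$.
- **(b)** $\kappa(u,x^2)=1$.
- **(c)** If $x\to y$ and $ux=uy$, then $\kappa(u,x)=\kappa(u,y)$.
- **(d)** If $x\to y$, then $\kappa(u,xy)=\kappa(u,yx)$.

The element $r_J$ inverts $t_u$. Hence $\theta(t_u^2)=1$ by (K), and
$$\kappa(u,r_J)=\theta(t_ur_Jt_u^{-1})=\theta(t_u^2r_J)=1.$$
Applying (K) along (4) to the homomorphism $\kappa(u,\cdot)$ gives (a) and (b). In (c), the element $xy^{-1}$ fixes $u$ and has square $x^2$. So $\kappa(u,xy^{-1})=1$ by (b) and torsion-freeness, which gives (c). Rule (d) follows from $yx=y^2\cdot xy$ and (b).

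If $u,v\in\Omega$ differ everywhere, put $e(u,v)=\kappa(u,(u\;v)^\flat)$, with transpositions taken coordinatewise. Suppose a pure $x$ carries $u$ to $v$. According to the kind of $x$, one of the following holds:
$$x\to(u\;v)^\flat,\qquad x\to(u\;v)^\sharp\leftarrow(u\;v)^\flat,\qquad (u\;v)^\flat\to x .$$
So $\kappa(u,x)=e(u,v)$ by (c). In view of (a), it remains to show $e(u,v)=1$ in the cases left by our splitting.

We have $e(o,v)=1$ by definition, and then $e(v,o)=1$ by (b). Now let $o,u,v$ differ pairwise everywhere, and choose $w\in\Omega$ differing everywhere from all three. The involutions $s=(u\;v)(w\;o)$ and $t=(v\;w)(u\;o)$ commute. Rule (d) for $s^\flat\to t^\sharp$ gives
$$e(u,v)e(v,w)=e(u,o)e(o,w)=1 .$$
Permuting $u,v,w$ cyclically, we obtain
$$e(u,v)=e(v,w)^{-1}=e(w,u)=e(u,v)^{-1}.$$
By torsion-freeness, $e(u,v)=1$. ∎

## 8. If $A$ is not syndetic, $P_A$ has the FPP

The poset $P_\emptyset$ is a single point, so assume $A\neq\emptyset$ and put $J=A\times\mathbb N$. Let $h:P_A\to P_A$ be monotone, and take $H,\Theta$ from Lemma 8(4). Denote their coordinates by $H_m:X\to K_m$ and $\Theta_m:\Gamma\to G_m$. Call $m\in J$ *essential* if $\Theta_m$ is nontrivial.

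### Step 1. An essential coordinate reads a single coordinate

**Claim.** For each essential $m$ there are an index $\tau(m)\in J$, a homomorphism $\theta_m:G_{\tau(m)}\to G_m$ and an element $\zeta_m\in G_m$ such that:

- **(i)** $\tau(m)$ lies in the row of $m$, and $o_{\tau(m)}\ge o_m$;
- **(ii)** $\Theta_m(\gamma)=\theta_m(\gamma_{\tau(m)})$ for all $\gamma\in\Gamma$;
- **(iii)** $H_m(\pi)=\theta_m(\pi_{\tau(m)})\,\zeta_m$ for all $\pi\in\Pi$;
- **(iv)** $\zeta_m^{-1}\theta_m(c_k)\zeta_m$ acts on $\mathbb N$ as $c_k$ does, for all $k\ge o_{\tau(m)}$.

*Proof.* We first reduce to an ultrafilter, as is usual for homomorphisms on products (compare [6]). Let
$$\mathcal U=\{S\subseteq J:\Theta_m(r_S)\ne1\}.$$
By Lemma 9, $S\notin\mathcal U$ if and only if $\Theta_m$ kills $\Gamma_S$. So the sets outside $\mathcal U$ form a proper ideal.

For $S\in\mathcal U$, consider the digraph $E_S=\prod_{i\in S}R_i$ with coordinatewise arcs. It is strongly connected by (2). Each $x\in E_S$ belongs to $\Gamma_S$ and is close to $1$ in $X$. Hence $H_m(1)$ is close to $\Theta_m(x)H_m(1)$. Lemma 5 gives a homomorphism $\varphi_S:E_S\to D_m$ with
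$$\operatorname{odd}(\Theta_m(x))=\{\varphi_S(x)\}.$$

Suppose $S,S'\in\mathcal U$ are disjoint. Then $r_{S\cup S'}=r_Sr_{S'}$, so a singleton is the symmetric difference of two singletons. This is impossible. Hence $\mathcal U$ is an ultrafilter. Moreover, $\Theta_m$ takes equal values on sequences that agree on a member of $\mathcal U$, and so does $\varphi_J$.

Suppose $\mathcal U$ is nonprincipal. Fix an injection $\nu:J\to\mathbb N$. For $t\in\mathbb N$ define $x^t\in E_J$ by
$$x^t_i=a_{\,o_i+\max(\nu(i)-t,\,0)}.$$
By Lemma 6(1), $\varphi_J(r_J)=r$ and $\varphi_J(x^t)=a_{k_t}$ for some $k_t\in\mathbb N$. There is a walk of length $2$ from $x^{t+1}$ to a sequence that agrees with $x^t$ off a finite set. So $k_t=k_{t+1}+1$ for all $t$, which is impossible.

Thus $\mathcal U$ is principal, at an index $i$ that we call $\tau(m)$. Singletons are null, so $\Gamma_{\{i\}}=G_i$. Let $\theta_m$ be the restriction of $\Theta_m$ to this subgroup. Then (ii) holds, and (i) follows from Lemma 6(2) applied to $\varphi_{\{i\}}$.

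Let $y\in X$ have $y_i=1$. Then $y$ is close to $xy$ for every $x\in R_i\subseteq\Gamma_{\{i\}}$, so $H_m(y)$ is a vertex by Lemma 5. The set of these $y$ is isomorphic to $X_{J\setminus\{i\}}$ and hence connected, while the vertices of $K_m$ form an antichain. So $H_m$ takes a constant value $\zeta_m\in G_m$ on this set. Each $\pi\in\Pi$ has the form $\pi_i\,y$ with $\pi_i\in\Gamma_{\{i\}}$ and $y_i=1$. This gives (iii).

By Lemmas 5 and 6(2), the element $\zeta_m^{-1}\theta_m(c_k)\zeta_m$ lies in a subgroup generated by a clique and has odd set $\{c_k\}$. The letters of a clique act as commuting permutations of order at most $2$. This gives (iv). ∎

### Step 2. Inessential coordinates can be made constant

Every point of $X^3$ is joined to $1$ by $12$ comparabilities. Hence $H(X^3)\subseteq X^L$, where $L=\|H(1)\|+24$. If $m$ is inessential, then $H_m$ is $\Gamma$-invariant. By Lemma 8(3), all its values then have norm at most $L$.

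Define $H^t:X\to X$ by
$$H^t_m=\begin{cases}H_m&\text{if $m$ is essential,}\\ \lambda_t\circ H_m&\text{otherwise.}\end{cases}$$
Each $H^t$ is monotone and satisfies $H^t(\gamma x)=\Theta(\gamma)H^t(x)$, so it induces a monotone self-map $h^t$ of $P_A$. Consecutive maps $h^t$ are comparable, and $h^{4L}=h$. By (AB), it suffices to find a fixed point of $h^0$.

By (iii), $H^0$ maps $\Pi$ into $\Pi$. We will find $\pi\in\Pi$ with
$$o_m\cdot H^0(\pi)_m=o_m\cdot\pi_m\quad\text{for all $m$ outside a null set.}\tag{5}$$
Then $H^0(\pi)\pi^{-1}\in\Gamma$, so $q(\pi)$ is a fixed point of $h^0$.

### Step 3. Coordinates that read themselves

Let $N_0$ be the set of essential $m$ with $\tau(m)=m$ and $o_m\cdot\zeta_m\ne o_m$. We claim that $N_0$ is null.

For $m\in N_0$, write $o_m\cdot\zeta_m=k+1$ with $k\ge o_m$, and put $\gamma_m=c_k$. Put $\gamma_m=1$ elsewhere. Then $\gamma\in\Gamma$, because each $\gamma_m$ fixes $o_m$. For $m\in N_0$ the letter $\gamma_m$ moves $o_m\cdot\zeta_m$, so $\Theta_m(\gamma)$ moves $o_m$ by (ii) and (iv). Since $\Theta(\gamma)\in\Gamma$, the set $N_0$ is null.

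### Step 4. Infinite chains of dependence occur in only finitely many rows

Call $m$ *active* if it is essential, $\tau(m)\neq m$, and $\theta_m(x)$ moves $o_m$ for some letter $x$. Call a row *bad* if it contains an infinite sequence $m,\tau(m),\tau^2(m),\dots$ of active indices.

Suppose infinitely many rows are bad. In each bad row $j$ choose such a sequence. Its levels increase strictly by (i), and they form an infinite set $O_j\subseteq A$. Since $A$ is not syndetic, $O_j$ has unbounded gaps.

Lemma 7(4) now gives active indices $m_j$ $(j\in T)$, in distinct rows, such that $\{\tau(m_j):j\in T\}$ is null and $\{m_j:j\in T\}$ is not. Let $\gamma_{\tau(m_j)}$ be a letter witnessing that $m_j$ is active, and let $\gamma$ be $1$ elsewhere. Then $\gamma\in\Gamma$, since its support is null. But $\Theta_{m_j}(\gamma)$ moves $o_{m_j}$ for every $j\in T$, so $\Theta(\gamma)\notin\Gamma$. This is a contradiction.

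So only finitely many rows are bad, and their union $N_1$ is null.

### Step 5. The fixed point

Put $\pi_m=1$ if $m\in N_1$, or $m$ is inessential, or $\tau(m)=m$. For every other $m\in J$, choose $\pi_m\in G_m$ of length at most $1$ with
$$o_m\cdot\pi_m=\begin{cases}o_m\cdot\zeta_m&\text{if $m$ is not active,}\\ o_m\cdot\theta_m(\pi_{\tau(m)})\,\zeta_m&\text{if $m$ is active.}\end{cases}$$
This recursion is well-founded: outside $N_1$, iterating $\tau$ reaches an index that is not active after finitely many steps. The resulting $\pi$ belongs to $\Pi$.

We check (5) for $m\notin N_0\cup N_1$.

- If $m$ is inessential, both sides equal $o_m$.
- If $\tau(m)=m$, the left side is $o_m\cdot\zeta_m=o_m$, as is the right side.
- If $m$ is active, (5) holds by (iii) and the choice of $\pi_m$.
- Otherwise the whole image of $\theta_m$ fixes $o_m$, and both sides equal $o_m\cdot\zeta_m$.

So $h$ has a fixed point. This completes the proof of Theorem 1. ∎

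## 9. Proof of Corollary 2

(1) Take $P=P_A$ and $Q=P_{\mathbb N\setminus A}$, where neither index set is syndetic. In each of them the orbit of $1$ is a minimal element. Identify these two elements to a point $*$, and let $R=P\cup Q$ carry the union of the two orders. Every chain lies in $P$ or in $Q$, and $R$ is chain-complete.

Collapsing either part to $*$ is a monotone retraction onto the other. So $P\times Q$ is a retract of $R\times R$. The FPP passes to retracts, so $R\times R$ lacks it.

Let $f:R\to R$ be monotone. By symmetry assume $f(*)\in P$. Let $\rho:R\to P$ be the retraction, and choose $p\in P$ with $\rho f(p)=p$. If $p\ne*$, then $f(p)=p$, since $p$ is its only preimage under $\rho$. If $p=*$, then $f(*)=\rho f(*)=*$. So $R$ has the FPP.

(2) If $\{1,\dots,k\}\in\mathcal F$, take one-point posets. Otherwise partition $\mathbb N$ into finite intervals of length at least $k$. Assign a member of $\mathcal F$ to each interval, so that every member is assigned to arbitrarily long intervals. Colour an interval assigned $F$ cyclically with the colours in $\{1,\dots,k\}\setminus F$. Let $A_i$ be the set of integers of colour $i$, and put $Q_i=P_{A_i}$.

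If $F\in\mathcal F$, then $\bigcup_{i\in F}A_i$ misses arbitrarily long intervals. If $F\notin\mathcal F$, then $F$ is contained in no member of $\mathcal F$. In that case $\bigcup_{i\in F}A_i$ meets every block of $k$ consecutive integers inside any one of the intervals, so it is syndetic. Theorem 1 finishes the proof. ∎

The construction does not decide the product problem for countable posets, or for posets without infinite chains.
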